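# Universal Banach spaces and compacta of size ℵ₁ exist only under the continuum hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Parovičenko's theorem, the continuum hypothesis (CH) yields a universal compact space of weight $\aleph_1$, a universal Boolean algebra of size $\aleph_1$ and a universal Banach space of density $\aleph_1$. We prove that each of these statements is equivalent to CH, even when Banach spaces are only required to embed isomorphically. More generally, we prove in ZFC that there is no isomorphically universal Banach space of density $\kappa$ for any regular uncountable $\kappa<2^{\aleph_0}$.

## 1. Introduction

A compact space is *universal* for a class if it belongs to the class and maps continuously onto every member. For Boolean algebras and Banach spaces, universality refers to embeddings. Banach spaces are real, and $\mathfrak c=2^{\aleph_0}$.

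Parovičenko [14] proved that $\beta\mathbb N\setminus\mathbb N$ maps onto every compact space of weight at most $\aleph_1$. Dow and Hart [4] proved the analogue for continua. Kubiś, Kucharski and Turek [12] proved it for categories of compact spaces with additional structure. These constructions have weight at most $\mathfrak c$, so they give universal objects of weight $\aleph_1$ under CH.

It is known that the *uniqueness* of Parovičenko spaces is equivalent to CH [3], and [12] proves the same for compact median spaces. We ask whether CH is needed for the *existence* of a universal object of weight $\aleph_1$.

### Previous results

- Kojman and Shelah [10] showed that there is no universal linear order or Boolean algebra of regular size $\kappa$ when $\aleph_1<\kappa<\mathfrak c$. Shelah and Usvyatsov [17] extended this to Banach spaces with *isometric* embeddings. Džamonja [5] extended it to "very positive" embeddings of $C(K)$ spaces. These proofs use club guessing and do not apply to $\aleph_1$.
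- At $\aleph_1$ the obstacle is real. Shelah showed that the failure of CH is consistent with a universal linear order [15] and with a universal graph [16] of size $\aleph_1$. See also Mekler [13]. In the other direction, [10] constructs a special first-order theory that has a universal model of size $\aleph_1$ exactly when CH holds.
- For arbitrary *isomorphic* embeddings, non-existence was known in particular forcing extensions, by work of Brech and Koszmider [1, 2] and Džamonja [6]. See also the survey [11].

To my knowledge, it was open whether the failure of CH is consistent with a universal Boolean algebra, compact space or Banach space of size $\aleph_1$. Nor was any assumption on cardinal arithmetic known to exclude an isomorphically universal Banach space of a given density.

### New results

**Theorem A.** *Let $\kappa$ be regular with $\aleph_1\le\kappa\le\mathfrak c$. There are separable, first countable compact spaces $K_r$ of weight at most $\kappa$, indexed by the nonempty sets $r$ of primes, with the following property. Every Banach space of density at most $\kappa$ contains an isomorphic copy of $C(K_r)$ for at most $\kappa$ many $r$.*

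**Corollary B.** *The following are equivalent.*

1. *CH.*
2. *There is a universal Boolean algebra of size $\aleph_1$.*
3. *There is a universal compact space of weight $\aleph_1$.*
4. *There is a universal continuum of weight $\aleph_1$.*
5. *There is an isometrically universal Banach space of density $\aleph_1$.*
6. *There is an isomorphically universal Banach space of density $\aleph_1$.*
7. *Some Banach space of density $\aleph_1$ contains isomorphic copies of all subspaces of $\ell_\infty$ of density at most $\aleph_1$.*

Here each class consists of the objects of size, weight or density at most $\aleph_1$.

**Corollary C.** *Let $\kappa<\mathfrak c$ be regular and uncountable. Then there is no isomorphically universal Banach space of density $\kappa$. In fact, at least $\mathfrak c$ spaces of density $\kappa$ are needed to contain isomorphic copies of all spaces of density $\kappa$.*

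**Corollary D.** *A Banach space containing isomorphic copies of all Banach spaces of density $\aleph_1$ has density at least $\min(\mathfrak c,\aleph_\omega)$. In particular, if $\mathfrak c<\aleph_\omega$, then the weight $\mathfrak c$ in Parovičenko's theorem is optimal.*

### Outline

The space $K_r$ is built from split Cantor sets. For each $q\in r$ it carries copies of an expander graph whose vertices are split points.

If $X$ contains too many of the spaces $C(K_r)$, then two embeddings $T_r,T_s$ almost agree on a finite list of test functions. We modify a functional $\varphi\in B_{X^*}$ in finitely many steps, each of which controls either $T_r^*\varphi$ or $T_s^*\varphi$. A random choice of steps distinguishes a prime $p\in r\setminus s$ from all primes in $s$. The two signed measures can then agree on the test functions only by gaining total variation, and this cannot continue for long.

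Comparing embeddings along a filtration goes back to [10]. Lemma 2 elaborates the classical fact that a closed subset of the split interval separates only countably many pairs of twin points. The final increment argument is in the spirit of James's non-distortion theorem [9].

## 2. Incomparable finite graphs

Let $V_n=(\mathbb Z/n\mathbb Z)^2$. Define permutations of $V_n$ by $\pi_0=\mathrm{id}$ and
$$\pi_1(x,y)=(x+2y,y),\qquad \pi_2(x,y)=(x+2y+1,y),$$
$$\pi_3(x,y)=(x,y+2x),\qquad \pi_4(x,y)=(x,y+2x+1).$$

We use the Gabber–Galil theorem [7] in the form of [8, Theorem 8.2]: the 8-regular Margulis graph on $V_n$ given by $\pi_1^{\pm1},\dots,\pi_4^{\pm1}$ has second eigenvalue at most $5\sqrt2$.

By the standard spectral bound, at least $\frac12(8-5\sqrt2)|S|$ edges leave any set $S$ with $|S|\le n^2/2$. The number of these edges is $2\sum_{l=1}^4|\pi_lS\setminus S|$. Hence
$$\sum_{l=1}^4|\pi_lS\setminus S|\ge |S|/5\qquad\text{whenever }|S|\le n^2/2. \tag{1}$$

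**Lemma 1.** *Let $p\ne q$ be primes and let $g,h:V_q\to V_p$ be any maps. Then $h(\pi_lv)\ne\pi_lg(v)$ for at least a fraction $1/100$ of the pairs $(l,v)\in\{0,\dots,4\}\times V_q$.*

*Proof.* Let $b_l$ be the number of $v$ with $h(\pi_lv)\ne\pi_lg(v)$. By the Chinese remainder theorem, $V_{pq}=V_q\times V_p$, with each $\pi_l$ acting coordinatewise. Let $S$ be the graph of $g$, so that $|S|=q^2\le(pq)^2/2$.

If $h(\pi_lv)=\pi_lg(v)$ and $h(\pi_lv)=g(\pi_lv)$, then $\pi_l(v,g(v))\in S$. Thus $|\pi_lS\setminus S|\le b_l+b_0$. By (1), $q^2/5\le4\sum_{l=0}^4b_l$. There are $5q^2$ pairs in all, so the claim follows. ∎

For a prime $q$ put $W_q=\{1,\dots,2q^2\}$. Identify each of its two halves with $V_q$. Call the first half *left* and the second half *right*.

For $0\le l\le4$, let $E_q^l$ be the set of pairs $(u,w)$ such that $u$ is the left copy of some $v\in V_q$ and $w$ is the right copy of $\pi_lv$. Then $E_q^l$ is a perfect matching of $W_q$, and $u<w$ for each edge $(u,w)$.

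## 3. The spaces $K_r$

Fix $\kappa$ as in Theorem A. Order $2^\omega$ lexicographically. Write $\operatorname{sgn}(t,x)=1,0,-1$ according as $t>x$, $t=x$ or $t<x$.

Choose distinct points $x_\xi\in2^\omega$ for $\xi<\kappa$, each with infinitely many digits $1$. Each set $\{t:t<x_\xi\}$ is then a disjoint union of infinitely many nonempty clopen sets.

For each $\delta<\kappa$ of cofinality $\omega$, fix a cofinal set $\Lambda_\delta\subseteq\delta$ of order type $\omega$. A *tail* is a set $L=\Lambda_\delta\setminus\alpha$ with $\alpha<\delta$, and we write $\delta(L)=\sup L$. A *test* is a triple
$$\tau=(l,a,b)\in\{0,\dots,4\}\times\{\pm1\}^2.$$

Let $r$ be a nonempty set of primes and $L$ a tail. The pairs $(q,F)$ with $q\in r$ and $F:W_q\to L$ strictly increasing form a countably infinite set. Use them to index a partition
$$\{t\in 2^\omega:t<x_{\delta(L)}\}=\bigsqcup_{(q,F)}N_r(L,q,F)$$
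into nonempty clopen sets.

Consider the compact product with coordinates
$$t_u\in2^\omega,\qquad e_{u,\xi}\in\{\pm1\},\qquad f_{L,\tau}\in[0,1],$$
where $u<\omega$, $\xi<\kappa$, $L$ is a tail and $\tau$ is a test. Let $P_r$ be the subset defined by the following conditions.

- **(P1)** If $t_u\ne x_\xi$, then $e_{u,\xi}=\operatorname{sgn}(t_u,x_\xi)$.
- **(P2)** If $e_{0,\delta(L)}=1$, then $f_{L,\tau}=1$.
- **(P3)** If $t_0\in N_r(L,q,F)$, then
$$f_{L,(l,a,b)}=q^{-2}\,\bigl|\{(u,w)\in E_q^l:\ (e_{u,F(u)},e_{w,F(w)})=(a,b)\}\bigr|.$$

These conditions are closed. By (P1), the hypotheses of (P2) and (P3) exclude each other for a given $L$. So $P_r$ projects onto $(2^\omega)^\omega$.

A point in the fibre over $(t_u)_u$ is determined by countably many coordinates: the $e_{u,\xi}$ with $t_u=x_\xi$, and the $f_{L,\tau}$ with $t_0=x_{\delta(L)}$. The fibres are therefore metrizable $G_\delta$ sets, and $P_r$ is first countable.

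Let $Q_r\subseteq P_r$ be the closure of a countable set whose projection is dense in $(2^\omega)^\omega$. Define
$$K_r=(Q_r)^\omega .$$
This is a separable, first countable compact space of weight at most $\kappa$.

Write $t^i_u$, $e^i_{u,\xi}$ and $f^i_{L,\tau}$ for the coordinate functions of the $i$-th factor, and put $t^i=(t^i_u)_u$. The *base map* $\mathbf t=(t^i)_i$ sends $K_r$ onto the compact metrizable space $((2^\omega)^\omega)^\omega$.

For $\gamma<\kappa$, let $\mathcal A^r_\gamma$ be the closed subalgebra of $C(K_r)$ generated by

- all continuous functions of $\mathbf t$,
- the $e^i_{u,\xi}$ with $\xi<\gamma$,
- the $f^i_{L,\tau}$ with $\delta(L)<\gamma$.

It has density less than $\kappa$. Let $\Sigma^r_\gamma$ be the $\sigma$-algebra it generates.

We identify $C(K_r)^*$ with the signed Radon measures on $K_r$. By the monotone class theorem, measures that agree on $\mathcal A^r_\gamma$ agree on $\Sigma^r_\gamma$.

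## 4. Switching the sides of split points

Fix a Banach space $X$ with a dense subset $\{v_\iota:\iota<\kappa\}$. Let $X_\gamma$ be the closed linear span of $\{v_\iota:\iota<\gamma\}$.

**Lemma 2.** *Let $T:C(K_r)\to X$ be a bounded operator. There is a closed unbounded set (club) $C\subseteq\kappa$ such that every $\gamma\in C$ has the following properties.*

*(a) $T\mathcal A^r_\gamma\subseteq X_\gamma$.*

*(b) There is a function $\varepsilon_\gamma:[\gamma,\kappa)\to\{\pm1\}$ such that, for every $\varphi\in B_{X^*}$ and $d\in\{\pm1\}$, some $\psi\in B_{X^*}$ agrees with $\varphi$ on $X_\gamma$ and satisfies*
$$|T^*\psi|\bigl(\{t^i_u=x_\xi,\ e^i_{u,\xi}\ne d\,\varepsilon_\gamma(\xi)\}\bigr)=0\qquad(i,u<\omega,\ \gamma\le\xi<\kappa).$$

It will be important that $\varepsilon_\gamma$ does not depend on $\varphi$.

*Proof.* Take a large regular $\chi$. Consider elementary submodels $M\prec H(\chi)$ that contain $\kappa$, $X$, $T$, $K_r$, the indexed family of coordinate functions, and the sequences $(v_\iota)$, $(x_\xi)$ and $(\mathcal A^r_\beta)$. There is a club $C$ of limit ordinals of the form $\gamma=M\cap\kappa$ for such $M$. Fix such $\gamma$ and $M$.

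For $\beta<\gamma$, regularity of $\kappa$ gives $T\mathcal A^r_\beta\subseteq X_{\beta'}$ for some $\beta'<\kappa$. By elementarity we can take $\beta'<\gamma$. The union of these $\mathcal A^r_\beta$ is dense in $\mathcal A^r_\gamma$, so (a) holds.

*Choice of $\varepsilon_\gamma$.* For $\vec\xi,\vec\eta\in\kappa^n$ put
$$\operatorname{dir}(\vec\xi,\vec\eta)=\bigl(\operatorname{sgn}(x_{\eta_k},x_{\xi_k})\bigr)_{k\le n}.$$
Let $\vec\xi$ be an increasing tuple from $[\gamma,\kappa)$. Call $\varepsilon\in\{\pm1\}^n$ *available* at $\vec\xi$ if every $A\in M$ with $\vec\xi\in A\subseteq\kappa^n$ contains some $\vec\eta$ with $\operatorname{dir}(\vec\xi,\vec\eta)=\varepsilon$. We claim that for some $\varepsilon$, both $\varepsilon$ and $-\varepsilon$ are available.

Let $\Gamma\subseteq\{\pm1\}^n$ be the set of unavailable vectors. Intersecting finitely many witnesses gives a set $A\in M$ containing $\vec\xi$ such that $\operatorname{dir}(\vec\xi,\vec\eta)\notin\Gamma$ for all $\vec\eta\in A$. The set
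$$A'=\{\vec\eta\in A:\ \operatorname{dir}(\vec\eta,\vec\zeta)\notin\Gamma\text{ for all }\vec\zeta\in A\}$$
belongs to $M$ and contains $\vec\xi$. So it contains some $\vec\eta\in M$.

The entries of $\vec\eta$ are below $\gamma$, so $\varepsilon=\operatorname{dir}(\vec\xi,\vec\eta)$ has no zero entry. Since $\vec\xi,\vec\eta\in A'$, neither $\varepsilon$ nor $-\varepsilon=\operatorname{dir}(\vec\eta,\vec\xi)$ lies in $\Gamma$. This proves the claim.

Availability passes to subtuples, as one sees by taking inverse images under coordinate projections. By compactness of $\{\pm1\}^{[\gamma,\kappa)}$, there is a function $\varepsilon_\gamma$ such that both $\varepsilon_\gamma$ and $-\varepsilon_\gamma$ restrict to available vectors at every finite increasing tuple.

*Choice of $\psi$.* Fix $\varphi$ and $d$. For a clopen set $N\subseteq2^\omega$, put
$$U(i,u,N,\eta)=\{t^i_u\in N\setminus\{x_\eta\}\},$$
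$$G(i,u,N,\xi)=\{t^i_u\in N,\ e^i_{u,\xi}\ne d\,\varepsilon_\gamma(\xi)\}.$$
Consider the following conditions on $\psi\in B_{X^*}$, for all $\rho>0$, $\iota<\gamma$, $\xi\ge\gamma$ and all $i,u,N$:
$$|\psi(v_\iota)-\varphi(v_\iota)|\le\rho, \tag{2}$$
$$|T^*\psi|\bigl(G(i,u,N,\xi)\bigr)\le|T^*\varphi|\bigl(U(i,u,N,\xi)\bigr)+\rho. \tag{3}$$
Each condition is weak$^*$ closed, because $G(i,u,N,\xi)$ is clopen.

Take finitely many of these conditions. We may assume that they have a common $\rho$. Let $\vec\xi=(\xi_1,\dots,\xi_n)$ list the ordinals occurring in the instances of (3).

For each instance of (2), choose a rational open interval of length less than $\rho$ containing $\varphi(v_\iota)$. For each instance $(i,u,N,\xi_k)$ of (3), choose a rational strictly between $|T^*\varphi|(U(i,u,N,\xi_k))$ and this number plus $\rho$.

Let $A$ be the set of $\vec\eta\in\kappa^n$ for which there is $\psi\in B_{X^*}$ such that

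- each $\psi(v_\iota)$ lies in its chosen interval, and
- each $|T^*\psi|(U(i,u,N,\eta_k))$ is less than its chosen rational.

All parameters in this definition lie in $M$, so $A\in M$. The functional $\varphi$ witnesses $\vec\xi\in A$. Hence there is $\vec\eta\in A$, with a witness $\psi$, such that $\operatorname{sgn}(x_{\eta_k},x_{\xi_k})=d\,\varepsilon_\gamma(\xi_k)$ for all $k$. By (P1),
$$G(i,u,N,\xi_k)\subseteq U(i,u,N,\eta_k).$$
So $\psi$ satisfies the chosen conditions.

By weak$^*$ compactness, one $\psi$ satisfies all instances of (2) and (3). It agrees with $\varphi$ on $X_\gamma$. In (3), let $N$ shrink to $\{x_\xi\}$ and let $\rho\to0$. The right side tends to $0$, which proves (b). ∎

## 5. Combining two operators

Fix sets of primes $r\ne s$ and bounded operators $T_y:C(K_y)\to X$ for $y\in\{r,s\}$. We call $r$ and $s$ the two *sides*. Let $C_y$ and $\varepsilon^y_\gamma$ be given by Lemma 2.

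A *move* is a triple $(y,\gamma,d)$ with $y\in\{r,s\}$, $\gamma\in C_y$ and $d=\pm1$. Its *level* is $\gamma$.

Let $\alpha<\alpha'$ belong to $C_r\cap C_s$. A *program* on $[\alpha,\alpha')$ is a finite sequence of moves $(y_k,\gamma_k,d_k)$, $k<n$, with
$$\alpha=\gamma_0<\gamma_1<\dots<\gamma_{n-1}<\gamma_n:=\alpha'.$$
Put $\gamma_k^+=\max\bigl(C_{y_k}\cap[\gamma_k,\gamma_{k+1}]\bigr)$. For $\xi\in[\gamma_k,\gamma_k^+)$, we say that the program *sets $\xi$ on side $y_k$* to the value $d_k\,\varepsilon^{y_k}_{\gamma_k}(\xi)$.

Fix a countable set $\Xi\subseteq\kappa$. A point of $K_y$ is *obedient* if the following holds for all $i,u$ and all $\xi\in\Xi$ that are set on side $y$: if $t^i_u=x_\xi$, then $e^i_{u,\xi}$ has the value to which $\xi$ is set.

The next lemma shows that mass on disobedient points requires an increase in total variation.

**Lemma 3.** *Given a program on $[\alpha,\alpha')$, a countable set $\Xi$ and $\varphi\in B_{X^*}$, there is $\psi\in B_{X^*}$ that agrees with $\varphi$ on $X_\alpha$ and has the following property for both sides $y$. Put*
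$$\mu_y=(T_y^*\varphi)|_{\Sigma^y_\alpha},\qquad \nu_y=(T_y^*\psi)|_{\Sigma^y_{\alpha'}},\qquad \Delta_y=\|\nu_y\|-\|\mu_y\|,$$
*where variations are computed on the indicated $\sigma$-algebras. Let $g:K_y\to[0,1]$ be $\Sigma^y_\alpha$-measurable and let $h:K_y\to[-1,1]$ be $\Sigma^y_{\alpha'}$-measurable. If $|h|\le g$ at all obedient points, then*
$$\Bigl|\int h\,d\nu_y\Bigr|\le\int g\,d|\mu_y|+2\Delta_y .$$

*Proof.* Start with $\varphi$ and apply Lemma 2(b) successively, using $T_{y_k}$, $\gamma_k$ and $d_k$ at step $k$. Let $\psi_k$ be the result of step $k$, and let $\psi$ be the final functional. Then $\psi=\varphi$ on $X_\alpha$, and $\psi=\psi_k$ on $X_{\gamma_{k+1}}$.

Fix $y$. By Lemma 2(a), $\nu_y$ extends $\mu_y$.

For each $k$ with $y_k=y$, let $B_k$ be the set of points that violate obedience for some $\xi\in\Xi\cap[\gamma_k,\gamma_k^+)$. Then $B_k\in\Sigma^y_{\gamma_k^+}$ and $|T_y^*\psi_k|(B_k)=0$. Since $\gamma_k^+\in C_y$ and $\gamma_k^+\le\gamma_{k+1}$, the measures $T_y^*\psi$ and $T_y^*\psi_k$ agree on $\Sigma^y_{\gamma_k^+}$. So $\nu_y$ vanishes on every $\Sigma^y_{\gamma_k^+}$-measurable subset of $B_k$.

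The set $B$ of disobedient points is the disjoint union of the sets $B_k\setminus\bigcup_{k'<k}B_{k'}\in\Sigma^y_{\gamma_k^+}$, where only moves on side $y$ are used. Therefore $\nu_y(A\cap B)=0$ for all $A\in\Sigma^y_\alpha$, and so $\mu_y(A)=\nu_y(A\setminus B)$. It follows that $\|\mu_y\|\le|\nu_y|(K_y\setminus B)$, that is,
$$|\nu_y|(B)\le\Delta_y.$$

On $\Sigma^y_\alpha$, the difference $|\nu_y|-|\mu_y|$ is a positive measure of total mass $\Delta_y$. Hence
$$\int|h|\,d|\nu_y|\le\int g\,d|\nu_y|+|\nu_y|(B)\le\int g\,d|\mu_y|+2\Delta_y.\qquad∎$$

## 6. One round

Keep the setting of Section 5, and fix a prime $p\in r\setminus s$.

Let $\alpha<\delta<\alpha'$ lie in $C_r\cap C_s$. Assume that $\delta$ has cofinality $\omega$ and is a limit point of $C_r$ and of $C_s$. It need not be a limit point of $C_r\cap C_s$. Put $L=\Lambda_\delta\setminus\alpha$ and $n=2p^2$.

Choose ordinals
$$\alpha=\gamma^s_0<\beta_1\le\xi_1<\gamma^r_1<\gamma^s_1<\beta_2\le\xi_2<\dots<\beta_n\le\xi_n<\gamma^r_n<\gamma^s_n<\delta$$
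with $\beta_j,\gamma_j^r\in C_r$, $\gamma^s_j\in C_s$ and $\xi_j\in L$. For $j\in W_p$ define the *zones*
$$Z^r_j=[\beta_j,\gamma^r_j),\qquad Z^s_j=[\gamma^s_{j-1},\gamma^s_j).$$
For $\xi\in Z_j^r$ put $o_j(\xi)=\varepsilon^r_{\beta_j}(\xi)\,\varepsilon^r_{\beta_j}(\xi_j)$. In particular $o_j(\xi_j)=1$.

Let $F^*(j)=\xi_j$. Choose $t^*\in(2^\omega)^\omega$ with
$$t_0^*\in N_r(L,p,F^*),\qquad t^*_j=x_{\xi_j}\quad(j\in W_p).$$

### The random program

Choose $\sigma=(z,l,J,a,b)$ at random as follows. The side $z\in\{r,s\}$, the label $l\in\{0,\dots,4\}$ and the signs $a,b$ are uniform and independent. The set $J\subseteq W_p$ contains exactly one endpoint of each edge of $E^l_p$, chosen by further independent fair coins.

Put $\tau(\sigma)=(l,a,b)$. Let $d_j=-a$ if $j$ is a left vertex, and $d_j=-b$ if $j$ is a right vertex.

The program $\Pi(\sigma)$ on $[\alpha,\alpha')$ consists of

1. the move $(z,\alpha,1)$;
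2. for each $j\in J$ in increasing order, the move $(r,\beta_j,d_j\varepsilon^r_{\beta_j}(\xi_j))$ followed by $(z,\gamma^z_j,1)$;
3. the move $(z,\delta,\varepsilon^z_\delta(\delta))$.

It has three properties.

- **(S1)** If $j\in J$, then each $\xi\in Z^r_j$ is set on side $r$ to $d_jo_j(\xi)$.
- **(S2)** Each $\xi\in[\alpha,\delta)\setminus\bigcup_{j\in J}Z^z_j$ is set on side $z$ to a value that does not depend on $(a,b)$.
- **(S3)** The ordinal $\delta$ is set on side $z$ to $1$.

Properties (S1) and (S3) are immediate.

For (S2), consider the last of the moves $(z,\alpha,1)$ and $(z,\gamma^z_j,1)$, $j\in J$, whose level is at most $\xi$. It suffices to find a point of $C_z$ that is above $\xi$ and is at most the level of the next move. If that level is $\delta$, take $\delta$. Otherwise it is $\beta_j$ for some $j\in J$ with $\xi<\gamma^z_j$. Since $\xi\notin Z^z_j$, the left endpoint of $Z^z_j$ is such a point.

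### Bounds for the test function

For a side $y$ and $t\in(2^\omega)^\omega$, we define numbers $0\le f_y^-(\sigma,t)\le f^+_y(\sigma,t)\le1$.

If $t_0\ge x_\delta$, put $f^+_y=1$. Put $f^-_y=1$ when $z=y$, and $f_y^-=0$ otherwise.

If $t_0<x_\delta$, then $t_0\in N_y(L,q,F)$ for a unique pair $(q,F)$. Call a vertex $u\in W_q$ *known* in either of two cases:

- $t_u\ne x_{F(u)}$. Its value is then $\operatorname{sgn}(t_u,x_{F(u)})$.
- $t_u=x_{F(u)}$, and $\Pi(\sigma)$ sets $F(u)$ on side $y$. Its value is then the value set.

Let $f^-_y$ be the fraction of edges $(u,w)\in E^l_q$ whose endpoints are both known and have values $(a,b)$. Let $f^+_y$ be the fraction of edges $(u,w)\in E^l_q$ such that $u$ is not known with value $-a$, and $w$ is not known with value $-b$.

These are Borel functions of $t$. If $L\cup\{\delta\}\subseteq\Xi$, then (P1)–(P3) and (S3) give, for every $i$,
$$f^-_y(\sigma,t^i)\le f^i_{L,\tau(\sigma)}\le f^+_y(\sigma,t^i)\quad\text{at all obedient points of }K_y. \tag{4}$$

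**Lemma 4.** *Let $c_0=1/3200$, and let $\mathbb E$ denote expectation over $\sigma$.*

*(i) $f^+_r(\sigma,t^*)=0$ for every $\sigma$.*

*(ii) $\mathbb E f^-_s(\sigma,t)\ge c_0$ for every $t$.*

*(iii) $\mathbb E f^-_r(\sigma,t)\ge c_0\,\mathbb E f^+_r(\sigma,t)$ for every $t$.*

*Proof.* (i) Every edge of $E^l_p$ has an endpoint $j\in J$. By (S1), this vertex is known with value $d_j$. So no edge is counted in $f_r^+$.

We turn to (ii) and (iii). If $t_0\ge x_\delta$, then $\mathbb Ef^-_y=1/2$ and both claims hold. So assume $t_0\in N_y(L,q,F)$, where $y$ is the side under consideration.

Say that $u\in W_q$ has *address* $j(u)=j$ if $t_u=x_{F(u)}$ and $F(u)\in Z^y_j$. A vertex has at most one address. Call an edge $(u,w)\in E^l_q$ *aligned* if both endpoints have addresses and $(j(u),j(w))\in E^l_p$.

**Claim.** Conditionally on $l$, each edge of $E^l_q$ that is not aligned is counted in $f_y^-$ with probability at least $1/32$.

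If both addresses exist, then $j(u)\le j(w)$, because $F$ is increasing. So the addresses are not the two endpoints of an edge of $E^l_p$, in either order. It follows that, with probability at least $1/4$, neither $u$ nor $w$ has an address in $J$. Independently, $z=y$ with probability $1/2$.

When both events occur, (S2) shows that $u$ and $w$ are known, with values that do not depend on $(a,b)$. These values equal $(a,b)$ with probability $1/4$. This proves the claim.

(ii) Here $q\in s$, so $q\ne p$. Define $g,h:V_q\to V_p$ as follows. Let $g(v)$ be the address of the left copy of $v$, if that address exists and is a left vertex. Let $h(v)$ be the address of the right copy of $v$, if that address exists and is a right vertex. Choose all remaining values arbitrarily.

If the edge of $E^l_q$ corresponding to $v$ is aligned, then $h(\pi_lv)=\pi_lg(v)$. By Lemma 1, at least $1/100$ of all pairs $(l,v)$ give edges that are not aligned. The claim now yields $\mathbb Ef_s^-\ge1/3200$.

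(iii) Condition on $l$. Call an edge $(u,w)$ *perfect* if it is aligned and
$$o_{j(u)}(F(u))=o_{j(w)}(F(w))=1.$$
By (S1), a perfect edge is never counted in $f_r^+$. It therefore suffices to show that every other edge is counted in $f^-_r$ with probability at least $1/32$.

The claim covers edges that are not aligned. Suppose that $(u,w)$ is aligned and $o_{j(u)}(F(u))=-1$. The case of $w$ is symmetric. With probability $1/4$ we have $z=r$ and $j(u)\in J$, and hence $j(w)\notin J$. Then $u$ is known with value $a$, by (S1). By (S2), $w$ is known with a value independent of $(a,b)$, and this value equals $b$ with probability $1/2$. So the edge is counted with probability at least $1/8$. ∎

## 7. Proof of Theorem A

We attach a signature to each $r$ for which $C(K_r)$ embeds in $X$. There will be only $\kappa$ possible signatures, and we show that distinct sets have distinct signatures.

### Signatures

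Choose an embedding $T_r:C(K_r)\to X$ and a positive integer $D$ such that
$$\|g\|\le\|T_rg\|\le D\|g\|\qquad(g\in C(K_r)).$$
Let $C_r$ be a club given by Lemma 2. Fix positive integers $m$ and $R$, depending only on $D$, such that
$$\frac4{m\sqrt{c_0}}\le\frac1{8D},\qquad \exp(-c_02^{-m}R)\le\frac1{8D}. \tag{5}$$
Put $\Theta=\{2^{-1},\dots,2^{-m}\}$. Choose ordinals
$$\alpha_0<\delta_0<\alpha_1<\delta_1<\dots<\alpha_{8DR}$$
in $C_r$ such that each $\delta_i$ is a limit point of $C_r$ of cofinality $\omega$. Let $L_i=\Lambda_{\delta_i}\setminus\alpha_i$.

Divide the indices $i<8DR$ into blocks $I_k=[kR,(k+1)R)$, for $k<8D$. For each block, each $\theta\in\Theta$ and each sequence of tests $\vec\tau=(\tau_i)_{i\in I_k}$, define
$$H^r_{k,\theta,\vec\tau}=\prod_{i\in I_k}\bigl(1-\theta f^i_{L_i,\tau_i}\bigr)\in\mathcal A^r_{\alpha_{(k+1)R}}.$$
These are finitely many functions with values in $[0,1]$. For each of them choose $\iota<\kappa$ with $\|T_rH^r_{k,\theta,\vec\tau}-v_\iota\|<1/8$.

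The *signature* of $r$ consists of $D$, the ordinals $\alpha_i$ and $\delta_i$, and the assignment $(k,\theta,\vec\tau)\mapsto\iota$. There are at most $\kappa$ signatures.

Suppose, for a contradiction, that $r\ne s$ have the same signature. Then
$$\|T_rH^r_{k,\theta,\vec\tau}-T_sH^s_{k,\theta,\vec\tau}\|<1/4\qquad\text{for all }k,\theta,\vec\tau. \tag{6}$$
By symmetry we may assume that there is a prime $p\in r\setminus s$.

Apply Section 6 to each triple $\alpha_i<\delta_i<\alpha_{i+1}$. This gives a point $t^{*i}$, random programs $\Pi_i(\sigma_i)$ and bounds $f^\pm_{y,i}$. Let $\Xi=\bigcup_i(L_i\cup\{\delta_i\})$.

Choose a point $x^*\in K_r$ with $t^i(x^*)=t^{*i}$ for all $i<8DR$. By the Hahn–Banach theorem there is $\varphi_0\in B_{X^*}$ such that $T_r^*\varphi_0$ is the Dirac measure at $x^*$.

### Estimates for a block

Fix $k$. Choose $\theta\in\Theta$ uniformly, and choose the $\sigma_i$ for $i\in I_k$, all independently. Define random functions on $K_y$ by
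$$\overline H_y=\prod_{i\in I_k}\bigl(1-\theta f^-_{y,i}(\sigma_i,t^i)\bigr),\qquad \underline H_y=\prod_{i\in I_k}\bigl(1-\theta f^+_{y,i}(\sigma_i,t^i)\bigr).$$
They are Borel functions of $\mathbf t$, so they are measurable for every $\Sigma^y_\gamma$.

Concatenate the programs $\Pi_i(\sigma_i)$, $i\in I_k$. The result is a program on $[\alpha_{kR},\alpha_{(k+1)R})$ that sets the same ordinals to the same values as its parts. Write $H^y=H^y_{k,\theta,\vec\tau}$ with $\tau_i=\tau(\sigma_i)$. By (4),
$$0\le\underline H_y\le H^y\le\overline H_y\le1\quad\text{at all obedient points of }K_y. \tag{7}$$

By Lemma 4(i), for every choice of $\theta$ and the $\sigma_i$,
$$\overline H_r(x^*)=1. \tag{8}$$

By independence, Lemma 4(ii) and (5), at every point of $K_s$ we have
$$\mathbb E\,\overline H_s\le\exp(-c_02^{-m}R)\le\frac1{8D}. \tag{9}$$

We also claim that at every point of $K_r$,
$$\mathbb E\,(\overline H_r-\underline H_r)\le\frac1{8D}. \tag{10}$$
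Fix the point and put $S=\sum_{i\in I_k}\mathbb Ef^+_{r,i}(\sigma_i,t^i)$. Conditionally on $\theta$, independence and Lemma 4(iii) give
$$\mathbb E\,\underline H_r\ge1-\theta S,\qquad \mathbb E\,\overline H_r\le e^{-c_0\theta S}.$$
If $S=0$, the expected difference is zero. Otherwise the conditional expectation of the difference is at most
$$\min\Bigl(\theta S,\ \frac1{c_0\theta S}\Bigr).$$
Sum this over $\theta\in\Theta$. The terms with $\theta S\le c_0^{-1/2}$ form a geometric progression with sum at most $2c_0^{-1/2}$, and so do the remaining terms. Dividing by $m$ and using (5) proves (10).

### The increment

We construct $\varphi_1,\dots,\varphi_{8D}\in B_{X^*}$, all agreeing with $\varphi_0$ on $X_{\alpha_0}$. Given $\varphi_k$, put
$$\mu_{y,k}=(T_y^*\varphi_k)|_{\Sigma^y_{\alpha_{kR}}},\qquad \Phi_k=\|\mu_{r,k}\|+\|\mu_{s,k}\|.$$
Each $\|\mu_{y,k}\|$ is at most $D$, so $\Phi_k\le2D$. Also $\Phi_0\ge1$.

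Let $k<8D$. The measures $\mu_{r,k}$ and $\mu_{s,k}$ are fixed before the random choices for block $k$ are made. By (9) and (10), we can therefore fix $\theta$ and $(\sigma_i)_{i\in I_k}$ so that
$$\int(\overline H_r-\underline H_r)\,d|\mu_{r,k}|+\int\overline H_s\,d|\mu_{s,k}|\le\frac14. \tag{11}$$

Apply Lemma 3 to $\varphi_k$ and the resulting program, and call the new functional $\varphi_{k+1}$. In the notation of that lemma, $\nu_y=\mu_{y,k+1}$ and $\Delta_r+\Delta_s=\Phi_{k+1}-\Phi_k$.

The measure $\nu_r$ agrees with the Dirac measure at $x^*$ on $\Sigma^r_{\alpha_0}$. So (8) gives $\int\overline H_r\,d\nu_r=1$.

Now use (7) and Lemma 3. On side $r$ take $h=\overline H_r-H^r$ and $g=\overline H_r-\underline H_r$. On side $s$ take $h=H^s$ and $g=\overline H_s$. We obtain
$$|1-\varphi_{k+1}(T_rH^r)|\le\int(\overline H_r-\underline H_r)\,d|\mu_{r,k}|+2\Delta_r,$$
$$|\varphi_{k+1}(T_sH^s)|\le\int\overline H_s\,d|\mu_{s,k}|+2\Delta_s .$$
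Together with (6) and (11), these give
$$1\le\tfrac14+\tfrac14+2(\Phi_{k+1}-\Phi_k).$$

Thus $\Phi_{k+1}\ge\Phi_k+1/4$ for every $k<8D$. Hence $\Phi_{8D}\ge1+2D$, which contradicts $\Phi_{8D}\le2D$.

So distinct sets have distinct signatures, and at most $\kappa$ of the spaces $C(K_r)$ embed in $X$. ∎

## 8. Proofs of the corollaries

**Corollary B.** The implication (1)⇒(2) is the Stone dual of Parovičenko's theorem [14]. The implication (1)⇒(4) is the theorem of Dow and Hart [4] that, under CH, the Čech–Stone remainder of $[0,\infty)$ is a universal continuum of weight $\aleph_1$.

For (2)⇒(3), use Stone duality and the fact that every compact space of weight at most $\aleph_1$ is a continuous image of a zero-dimensional compact space of weight at most $\aleph_1$.

Suppose that $K$ witnesses (3) or (4), and let $Y$ be a Banach space of density at most $\aleph_1$. The ball $B_{Y^*}$ with the weak$^*$ topology is a continuum of weight at most $\aleph_1$, so $K$ maps onto it. This gives isometric embeddings $Y\to C(B_{Y^*})\to C(K)$, and (5) follows.

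The implications (5)⇒(6)⇒(7) are trivial.

Finally, assume (7) and take $\kappa=\aleph_1$ in Theorem A. Each $K_r$ is separable, so $C(K_r)$ is isometric to a subspace of $\ell_\infty$ of density at most $\aleph_1$. Hence one space of density $\aleph_1$ contains $C(K_r)$ for all $\mathfrak c$ indices $r$. Theorem A gives $\mathfrak c\le\aleph_1$. ∎

**Corollary C.** If $\lambda$ spaces of density $\kappa$ together contain all the $C(K_r)$, then $\mathfrak c\le\lambda\cdot\kappa$ by Theorem A. Since $\kappa<\mathfrak c$, this forces $\lambda\ge\mathfrak c$. ∎

**Corollary D.** Suppose that the space has density $\aleph_n$ with $1\le n<\omega$. By induction on $n$, a set of size $\aleph_n$ has a family of at most $\aleph_n$ subsets of size $\aleph_1$ that is cofinal under inclusion among all such subsets.

Apply this to a dense set. We get at most $\aleph_n$ closed subspaces of density at most $\aleph_1$ such that every subspace of density at most $\aleph_1$ lies in one of them. Theorem A with $\kappa=\aleph_1$ then gives $\mathfrak c\le\aleph_n$. The statement about compact spaces follows by passing to $C(K)$ as above. ∎

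**Remarks.** Džamonja [5] conjectured that the least size of a jointly universal family is the same for Boolean algebras of size $\kappa$ as for Banach spaces of density $\kappa$ with isomorphic embeddings. The second number is at most the first, and the first is at most $2^\kappa$. So Corollary C confirms the conjecture for every regular uncountable $\kappa$ with $2^\kappa=\mathfrak c$. Under Martin's axiom this covers all regular uncountable $\kappa<\mathfrak c$.

The proof does not cover singular densities below $\mathfrak c$. It also leaves open whether CH is needed for a universal compact median space of weight $\aleph_1$ in the category studied in [12].
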